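\documentclass{article}
\usepackage[utf8]{inputenc}
\usepackage{geometry}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}{Definition}[section]
\newcommand{\detset}{\mathcal{D}_n}
\newcommand{\Had}{\mathcal{H}_n}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\e}{\mathbf{e}}
\newcommand{\uu}{\mathbf{u}}
\newcommand{\one}{\mathbf{1}}

\begin{document}
\title{Determinants of binary matrices achieve every integral value up to a constant fraction of Hadamard's bound}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Let $d_n$ be the least positive integer that no $n\times n$ matrix with entries in $\{0,1\}$ has as its determinant. We prove that $d_n\ge c\,(n+1)^{(n+1)/2}/2^n$ for all $n$, with $c>0$ absolute. Hadamard's inequality gives a matching upper bound, so this determines both $d_n$ and the number of distinct determinants up to a constant factor. Earlier lower bounds were $\Omega(2^n/n)$, due to Shah, and $\exp(\frac12n\log n-7n\log\log n)$, due to Shitov.
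\end{abstract}

\section{Introduction}
A matrix is \emph{binary} if its entries lie in $\{0,1\}$, and a \emph{sign matrix} if they lie in $\{-1,1\}$. Write $\detset$ for the set of determinants of binary matrices of order $n$, and $d_n$ for the least positive integer outside $\detset$.\footnote{The determinants of sign matrices of order $n+1$ are the elements of $\detset$ multiplied by $\pm2^n$. We use this in Lemma \ref{reduce}.} By Hadamard's inequality, no element of $\detset$ exceeds
\[\Had=(n+1)^{(n+1)/2}/2^n\]
in absolute value. The set $\detset$ need not be an interval. Gaps first appear at $n=7$ \cite{metropolis,craigen}, and further small orders are treated in \cite{orrick,zivkovic}. For large $n$, a construction of Paseman \cite{paseman} gave $d_n=\Omega(1.618^n)$, and Shah \cite{shah} improved this to $\Omega(2^n/n)$. Shitov \cite{shitov} then proved $d_n\ge\exp(\frac12n\log n-7n\log\log n)$ for large $n$. This has the right leading term in the exponent, but is smaller than $\Had$ by a factor $\exp(\Theta(n\log\log n))$.

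We close the gap, showing that
\[d_n=\Theta(\Had)\qquad\text{and}\qquad|\detset|=\Theta(\Had).\]
There is no restriction on $n$, and the Hadamard conjecture is not assumed. We make no attempt to find the best constant. It cannot be $1-o(1)$ for all $n$, because of Barba's bound for even $n$ (see \cite{bos}).

As in \cite{shah}, the last step of the construction varies a single line of a matrix whose cofactors have been arranged in advance. The difficulty is that a sign matrix with determinant this large is nearly orthogonal, which leaves little room for arranging anything. We therefore start from a particular nearly orthogonal sign matrix and change only $O(n)$ of its entries. A block elimination turns its determinant into $\det(\lambda I+E+F)$, where $\lambda\approx n/4$, the matrix $E$ is constant on small blocks, and $F$ is a sparse matrix that we choose. A long path in $F$ produces the powers of $\lambda$, and relocating $O(1)$ entries of $F$ sets one base-$\lambda$ digit of the determinant. This handles almost all digits. The leading digits are set by a greedy approximation, and the few in between by an exact identity. For this to work the cofactors must be coprime, which we arrange by a random choice followed by a sieve.

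Several ingredients are borrowed. Tilings by rank-one blocks go back to Kharaghani \cite{kharaghani}, and such blocks are used to combine Hadamard matrices of different orders in \cite{partial}. Our extra rows and columns are chosen as in \cite{best,bos}. Simulating large entries by gadgets is the method of \cite{shitov}. Twin nodes, and sharing one large gadget among many positions, appear in Jain's work on spanning trees \cite{jain}.

\section{Lemmas}
Throughout, $N=n+1$ is large and implied constants are absolute. We write $\|\cdot\|$ for the Euclidean or operator norm, $\|\cdot\|_F$ for the Frobenius norm, and $H_s$ for a Hadamard matrix of order $s$. We use three known facts.
\begin{itemize}
\item[(F1)] There is a power of two $g=N^{o(1)}$, $g\ge8$, such that every positive multiple of $g$ up to $N$ is a Hadamard order. Indeed, the proof of Lemma D.1 of the preprint \cite{trade} constructs Hadamard matrices of order $2^{\lceil17\sqrt t\rceil}h$ for all large $t$ and all $1\le h<2^t$. Also, $p+1$ is a Hadamard order for every prime $p\equiv3\pmod4$ \cite{paley}.
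\item[(F2)] There is $\theta>0$ such that, for large $x$ and any power of two $k\le x^\theta$, every odd residue class modulo $k$ contains a prime in $[x,x+x^{1-\theta}]$ \cite{gallagher,tz}.
\item[(F3)] If one residue class is forbidden modulo each of $k\ge2$ primes, then every interval of length $C_0k^2\log^2k$ contains an allowed integer, where $C_0$ is absolute \cite{iwaniec}.
\end{itemize}

\subsection{Nearly orthogonal matrices}
For a square matrix $A$ with singular values $\sigma_i$, let $\delta(A)=(\sum(\sigma_i-1)^2)^{1/2}$. This is the Frobenius distance from $A$ to the orthogonal group. Call a sign matrix $M$ of order $N$ \emph{nearly orthogonal} if $\delta(M/\sqrt N)=O(1)$ and $\|M^{-1}\|=O(N^{-1/2})$.

\begin{lemma}\label{det}
If $M$ is nearly orthogonal, then $\|M^TM-NI\|_F=O(N)$ and $|\det M|=\Omega(N^{N/2})$.
\end{lemma}
\begin{proof}
The eigenvalues $x_i$ of $M^TM/N$ are bounded above and away from zero, so $\sum(x_i-1)^2=O(1)$. They sum to $N$, so $\sum\log x_i\ge\sum(x_i-1)-O(\sum(x_i-1)^2)\ge-O(1)$.
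\end{proof}

\begin{definition}
An $(s,w)$-core is a sign matrix $D$ of order $s$ together with a partition of $[s]$ into $w$ parts. If $V$ is the $s\times w$ incidence matrix of the partition, the defect of the core is $\delta(\hat D)$, where
\[\hat D=\frac1{\sqrt s}\begin{bmatrix}D&\sqrt w\,V\\ \sqrt w\,V^T&0\end{bmatrix}.\]
\end{definition}

Let $q$ be a Hadamard order. For each $t\in[q]$ let $\uu_{t1},\dots,\uu_{tq}$ be the columns of a Hadamard matrix, with $\uu_{tt}=\one$. Given matrices $A_{tt'}$ of order $s$, their \emph{tiling} is the block matrix of order $q^2s$ whose $(t,t')$ block, or \emph{tile}, is $\uu_{tt'}\uu_{t't}^T\otimes A_{tt'}$. On block $t$, use the orthonormal basis $q^{-1/2}\uu_{tt'}\otimes\e_c$. In this \emph{tile basis} the tiling is, up to permuting rows and columns, the direct sum of the matrices $qA_{tt'}$.

\begin{lemma}\label{glue}
Below, $D_t$ denotes an $(s,w_t)$-core of defect $\delta_t$, with $w_t\le s$.
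\begin{enumerate}
\item[(a)] If $w$ and $h\ge2$ are Hadamard orders and $s=w(h-1)$, there is an $(s,w)$-core of defect $O(w/\sqrt s)$.
\item[(b)] If $q,s$ are Hadamard orders and $w=w_1+\dots+w_q$, then $D_1,\dots,D_q$ give a $(q^2s,w)$-core whose squared defect is $O(\mathcal E)$, where $\mathcal E=\sum_t\big(\delta_t^2+(\sqrt{w_t}-\sqrt{w/q})^2\big)$.
\item[(c)] If $s+\rho$ is a Hadamard order and $0\le\rho\le s$, then $D_1,D_2$ give a $(4s+2\rho,w_1+w_2)$-core of defect
\[O\big(\delta_1+\delta_2+|\sqrt{w_1}-\sqrt{w_2}|+(\rho+w_1+w_2)/\sqrt s\big).\]
\end{enumerate}
\end{lemma}
\begin{proof}
(a) Normalize $H_h$ to have a row and a column of ones, and delete them to get $H'$. Take $D=H_w\otimes H'$ and $V=I_w\otimes\one$. Then $H_w\otimes H_h$ consists of $D$ bordered by $VH_w$ and $H_wV^T$, with corner $H_w$. Multiplying the last block row and column by $H_w^T/\sqrt w$ gives $\sqrt s\hat D$, except for a corner of Frobenius norm $w$. Rescaling from $\sqrt{s+w}$ to $\sqrt s$ costs a further $O(w/\sqrt s)$.

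(b) Take the tiling with $A_{tt}=D_t$ and all other $A_{tt'}$ Hadamard. Its parts are the sets $\{t\}\times[q]\times P$, with $P$ a part of $D_t$. In the tile basis, the new $\hat D$ is a direct sum of orthogonal matrices and of the $\hat D_t$ with $\sqrt{w_t}$ replaced by $\sqrt{w/q}$. As $\|V_t\|_F^2=s$, this replacement moves $\hat D_t$ by $\sqrt2\,|\sqrt{w_t}-\sqrt{w/q}|$.

(c) Write $H_{s+\rho}=\left[\begin{smallmatrix}A&U\\U'&W\end{smallmatrix}\right]$ with $A$ of order $s$. Form the tiling with $q=2$, $A_{tt}=D_t$ and $A_{12}=A_{21}=A$, so that $\uu_{12}=\uu_{21}=\uu=(1,-1)^T$. Let $\mathbf h_1,\mathbf h_2$ be the columns of $H_2$. Add $2\rho$ columns, equal to $\uu\mathbf h_t^T\otimes U$ on block $t$, and $2\rho$ rows, equal to $\mathbf h_t\uu^T\otimes U'$ on block $t$. Fill the corner with ones. Take parts as in (b), and put the new indices into any parts. The corner and these new memberships contribute $O((\rho+w_1+w_2)/\sqrt s)$ to the defect. Without them, use the tile basis, and the basis $2^{-1/2}\mathbf h_t\otimes\e_c$ on the new indices. We obtain the two summands coming from $D_1,D_2$ as in (b), and two copies of $2\left[\begin{smallmatrix}A&U\\U'&0\end{smallmatrix}\right]$. Restoring $W$ and correcting the normalizations costs $O(\rho/\sqrt s)$.
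\end{proof}

\begin{lemma}\label{cores}
There is a constant $0<\epsilon<10^{-4}$ with the following property. For every multiple $n'$ of $8$ in $[N/3,N]$ there are a power of two $K\asymp N^\epsilon$ and Hadamard orders $s,r$ such that, with $q=K^4$,
\[n'=q^2s+r,\qquad N^{0.4}\le r=o(\sqrt N),\]
and there are $(s,w_t)$-cores $D_1,\dots,D_q$ with $\sum w_t=r$ for which the quantity $\mathcal E$ of Lemma \ref{glue}(b) is $o(1)$.
\end{lemma}
\begin{proof}
Fix an integer $m\ge\max(1000,2/\theta)$, put $X=N^{1/(2m+25)}$, and take $K\asymp X^{1/8}$. Call an integer \emph{round} if $2g$ divides it. The letters (a), (b), (c) refer to Lemma \ref{glue}.

If $s\le N$ and $w$ are round and $gw\le\sqrt s$, there is an $(s,w)$-core of defect $O(gw/\sqrt s)$, which we call \emph{standard}. To build it, let $h$ be the largest multiple of $g$ with $s'=(w/2)(h-1)\le s/4$. Apply (c) to two $(s',w/2)$-cores from (a), using the Hadamard order $s/2-s'$.

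Say that $(S,W)$ is \emph{reached} if, for some constant $\eta>0$, an $(s,w)$-core of defect $O(X^{-0.2})$ exists whenever
\[s\text{ is round},\quad w\equiv n'\ (\mathrm{mod}\ 2g),\quad |s/S-1|\le\eta X^{-6},\quad|w/W-1|\le\eta X^{-0.7}.\]

We first reach one pair. By (F2) there are primes $p_1\asymp X$ and $p_2\asymp X^{10}$, both congruent to $n'/2-1$ modulo $g$, and hence to $3$ modulo $4$. Put $w_0=p_1+1$. Let $h$ be any multiple of $g$ with $s'=w_0(h-1)\in[p_2-X^4,p_2]$. Then (a), and (c) with the Hadamard order $p_2+1$, give a core with $2w_0\equiv n'\pmod{2g}$ parts, defect $O(X^{-1})$, and round order $2(s'+p_2+1)$. These orders form a progression of difference $2gw_0$ spanning an interval of length about $2X^4$. Let $S_0$ be its midpoint. Then $(4S_0,4w_0)$ is reached. Indeed, given $(s,w)$, choose $s''$ in the progression with $0\le s/4-s''\le2gw_0$. Combine its core by (c) with a standard $(s'',w-2w_0)$-core, using the Hadamard order $s/2-s''$.

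Now suppose that $(S,W)$ is reached, that $W=\Omega(X)$ and $W^2/S\asymp X^{-8}$, and that $2\le k=O(\min(W^{1/2},X^7))$. Let $s'$ be round and $w'\equiv n'\pmod{2g}$, with $(s',w'/k)$ within half of the above tolerances of $(S,W)$. Write $w'=w_1+\dots+w_k$ with $w_1\equiv n'\pmod{2g}$, the other terms round, and all terms within $4g$ of $w'/k$. Using standard cores for $t\ge2$, we get $(s',w_t)$-cores with
\begin{equation}\label{split}
\mathcal E=O\big(X^{-0.4}+kg^2W^2/S+kg^2/W\big)=O(X^{-0.4}).
\end{equation}
If $k$ is a multiple of $g$ and $4k^2S=o(N)$, it follows that $(4k^2S,2kW)$ is reached, with $\eta/4$ in place of $\eta$. Given $(s,w)$, take $s'$ round with $0\le s/4-k^2s'<2gk^2$, and take $w'\equiv n'\pmod{2g}$ within $2g$ of $w/2$. By \eqref{split} and (b) we get a $(k^2s',w')$-core. Combine it by (c) with a standard $(k^2s',w-w')$-core, using the Hadamard order $s/2-k^2s'$. Here $\rho=O(gk^2)$, so all new error terms are $O(X^{-0.2})$.

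Apply this step $2m$ times with $k\asymp X^{1/2}$, and once more with $k\asymp X^7$. The last $k$ can be chosen so that the resulting pair satisfies $q^2S=n'(1+O(gX^{-7}))$, and then $W\asymp X^{m+8}$. By (F2) there is $r=qW(1+O(X^{-1}))$ with $r\equiv n'\pmod{2gq^2}$ and $r-1$ prime. This $r\asymp X^{m+8.5}$ is a Hadamard order, and $s=(n'-r)/q^2$ is round and equals $S(1+o(X^{-6}))$. Finally apply \eqref{split} with $k=q$.
\end{proof}

\subsection{Lattices and digits}
Put $\ell=\lceil4\log_2N\rceil$. A family of integer vectors is \emph{primitive} if it is linearly independent modulo every prime. The quotient by such a family is free. Call an integer matrix or family \emph{moderate} if its dimensions are at most $N$ and its entries are $N^{O(N)}$. A nonzero minor of a moderate matrix has at most $N^3$ prime divisors.

\begin{lemma}\label{band}
Let $Y$ be a moderate $(m+\ell)\times m$ matrix with $m\ge2\ell$. Suppose that at each position $(i,j)$ with $|i-j|\le5\ell$ we may add, or not add, a prescribed sign. This can be done so that the columns of $Y$ are primitive, and so are its first $m-\ell$ rows.
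\end{lemma}
\begin{proof}
Choose $\ell'\in[\ell,3\ell)$ congruent to $m+\ell$ modulo $2\ell$. Consider the leading submatrices of sizes
\[\ell'\times0,\quad\ell'\times(\ell'+\ell),\quad(\ell'+2\ell)\times(\ell'+\ell),\quad(\ell'+2\ell)\times(\ell'+3\ell),\quad\dots,\quad(m+\ell)\times m.\]
We give each in turn full rank modulo every prime, changing only its new entries. By symmetry it suffices to treat a step that adds columns. The current cokernel $\Gamma$ is free of some rank $d<3\ell$, and $d+\ell$ columns are added. The previous submatrix is surjective, so $\Gamma$ is generated by the coordinate vectors of the most recently added rows (all rows, at the first step). Change the entries of the new columns in these rows independently with probability $1/2$. All these positions lie in the band. We need the new columns to generate $\Gamma$.

Over any field, a new column lies in a given subspace of codimension $c$ with probability at most $2^{-c}$, since $c$ of the allowed changes are independent modulo that subspace (this is Odlyzko's observation \cite{odlyzko}). So the first $d$ columns are independent over $\mathbb Q$ with probability at least $\prod_{c\ge1}(1-2^{-c})>1/4$. Also, if $c$ is the codimension of the span so far modulo a given prime, each further column at least halves the expectation of $2^c-1$.

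Fix $k\le d$, and condition on the first $k$ columns, assumed independent over $\mathbb Q$. At most $N^3$ primes see their first dependence at column $k$. For each of them $c=d-k+1$, and $d+\ell-k$ columns remain. So the columns fail to span modulo that prime with probability at most $2^{1-\ell}$. As $dN^32^{1-\ell}<1/4$, some choice spans modulo every prime.
\end{proof}

\begin{lemma}\label{sieve}
Let $\Gamma$, of rank at least $2$, be the quotient of $\Z^m$ by a moderate primitive family. Suppose that $\gamma_0,\dots,\gamma_{2\ell}$ generate $\Gamma$, and that $\mathbf c$ is nonzero in $\Gamma/p\Gamma$ for each prime $p$ dividing a given integer $\mu=N^{O(N)}$. Suppose that these vectors have entries $N^{O(N)}$. Then $\mathbf c+\mu\sum x_i\gamma_i$ is primitive in $\Gamma$ for some integers $0\le x_i\le N^7$.
\end{lemma}
\begin{proof}
We may assume $\gamma_0\ne0$ in $\Gamma$. Let $\mathcal P$ be the set of primes $p\nmid\mu$ with $\gamma_0\in p\Gamma$, so $|\mathcal P|\le N^3$. Take one more prime $p_0\nmid\mu$. For each $p\in\mathcal P\cup\{p_0\}$ choose a nonzero functional on $\Gamma/p\Gamma$ that kills $\gamma_0$, and assign $p$ to the last $i$ for which it does not kill $\gamma_i$. By (F3) we can choose $x_1,x_2,\dots$ in turn so that none of the functionals vanishes at $\mathbf c'=\mathbf c+\mu\sum_{i\ge1}x_i\gamma_i$. Then $\mathbf c'$ and $\gamma_0$ are independent modulo $p_0$, hence modulo all but at most $N^3$ primes. Now $\mathbf c'+\mu x_0\gamma_0$ is nonzero modulo the primes of $\mathcal P$ and those dividing $\mu$, whatever $x_0$ is. Each other exceptional prime forbids at most one residue of $x_0$. Apply (F3) again.
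\end{proof}

\begin{lemma}\label{digits}
Let $K^C\ge\lambda\ge2$ and $L\ge K$, and put $\beta_l=\big(\lambda^{K-1}(\lambda^L+K)\big)^l$. Every integer $x$ with $|x|<\lambda^{D-2CL}$ satisfies
\[\lambda^{CL}x=\sum_{l=0}^{C-1}\sum_{d=L}^{D}x_{ld}\,\lambda^d\beta_l\]
for some integers $|x_{ld}|\le2^CK$.
\end{lemma}
\begin{proof}
Expand $x$ in base $\lambda$ and each digit in base $K$. This gives $x=\sum_{l<C}y_l(\lambda)K^l$, where the polynomials $y_l$ have degree less than $D-2CL$ and coefficients less than $K$ in absolute value. Put $\phi=\lambda^L+K$ and expand $K^l=(\phi-\lambda^L)^l$. Then $x=\sum_{l<C}p_l(\lambda)\phi^l$, where the $p_l$ have degree less than $D-CL$ and coefficients at most $2^CK$ in absolute value. Finally $\lambda^{CL}\phi^l=\lambda^{CL-l(K-1)}\beta_l$, and $L\le CL-l(K-1)\le CL$.
\end{proof}

\section{Construction}
We first build a nearly orthogonal matrix $M_0$ and reduce its determinant to that of a matrix with a sparse adjustable part. We then choose this part, leaving one column free. Finally we use that column to obtain any given integer.

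\subsection{The starting matrix}
Write $N=2n'+\kappa$ with $8\mid n'$ and $1\le\kappa\le16$, and take $K,q,s,r,D_t$ from Lemma \ref{cores}. We use a tiling with $q$ blocks, numbered modulo $q$. Its $q^2s$ indices, together with $r$ \emph{border} indices, are called \emph{nodes}.

Call $t'$ \emph{near} $t$ if $t'-t$ is one of the $64$ values $0,\pm1,\dots,\pm31,q/2$. Take the $\uu_{tt'}$ from the columns of $H_{64}\otimes H_{q/64}$, both factors having a column of ones, so that the near $t'$ receive the columns of the form $\mathbf h\otimes\one$. This divides each block into $64s$ \emph{classes} of $q/64$ nodes, such that the vectors $\uu_{tt'}\otimes\e_c$ with $t'$ near $t$ span the vectors constant on classes. Each border node is a class by itself. A vector or matrix is \emph{coarse} if its entries depend only on the classes of the indices.

Let $A_{tt'}=H_s$ and $A_{t't}=H_s^T$ for $1\le t<t'\le q$. Let $A_{tt}=\Sigma_tD_t$, where the diagonal sign matrix $\Sigma_t$ makes the diagonal positive. Let $V$ be the incidence matrix of the $r$ parts defined in the proof of Lemma \ref{glue}(b), and let $\Sigma=\bigoplus_t I_q\otimes\Sigma_t$. Put
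\[H=\begin{bmatrix}\text{tiling}&\Sigma VH_r\\H_rV^T&\one\one^T\end{bmatrix}.\]
Write $t\to t+d$ for $1\le d\le31$, except that $1\to3$ and $4\to6$ are replaced by $3\to1$ and $6\to4$. A position $(i,j)$ of $H$ is \emph{open} in three cases:
\begin{itemize}
\item $j$ is in block $t$, $i$ is in block $t'$, and $t\to t'$;
\item $j$ is in the border and $i$ is in a block other than $20$;
\item $j$ is in block $20$ and $i$ is in the border.
\end{itemize}
Split $H=Z+T+\Delta+Y$ by position. Here $Z$ consists of the tiles between blocks that are not near, $T$ of the open positions, $\Delta$ of the diagonal tiles and the corner, and $Y$ of the rest. The matrices $T,\Delta,Y$ are coarse. If $P$ is the orthogonal projection onto the coarse vectors, the tile basis shows that
\begin{equation}\label{Z}
Z=Z^T,\qquad ZP=0,\qquad Z^2=q^2s\,(I-P).
\end{equation}
Also $T^3=0$. Indeed, the relation $\to$ has no loops or $2$-cycles, so by orthogonality of the $\uu_{tt'}$ the only nonzero contribution to $T^2$ leads from block $20$ through the border to the other blocks. Its image has the form $\one\otimes\mathbf z$ on each block and vanishes on block $20$ and the border, so $T$ kills it.

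Define the sign matrix
\[M_1=\begin{bmatrix}Z+Y+\Delta+T&Z+Y-\Delta+T\\Z+Y+\Delta-T&-(Z+Y-\Delta)+T\end{bmatrix}.\]
We add $\kappa$ extra rows and columns. For $k\le\kappa$ put $d=k+2$. For each $t$, write $A=A_{t+d,t}$ and choose a sign vector $\mathbf w$ with $\|A^T\mathbf w\|_1\ge s^{3/2}/2$; a random one achieves this on average. Let $\mathbf p_k$ equal $\uu_{t+d,t}\otimes\mathbf w$ on block $t+d$, and let $\mathbf p'_k$ equal $\uu_{t,t+d}\otimes\operatorname{sgn}(A^T\mathbf w)$ on block $t$, with $\operatorname{sgn}0=1$. Let both equal $1$ on the border. These are coarse sign vectors. Adjoin to $M_1$ the columns $(\mathbf p_k,-\mathbf p_k)$, the rows $(\mathbf p'_k,\one)$, and a corner of ones. Call the result $M_0$.

\begin{lemma}\label{start}
$M_0$ is nearly orthogonal.
\end{lemma}
\begin{proof}
Taking sums and differences of the two halves of the rows, $M_1$ is orthogonally equivalent to
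\[\sqrt2\begin{bmatrix}Z+Y+\Delta&T\\T&Z+Y-\Delta\end{bmatrix}.\]
Discard the corner of $H$, whose Frobenius norm is $r=o(\sqrt N)$. Pass to the tile basis, and multiply the border rows and columns by $H_r^T/\sqrt r$. Up to signs and order of rows and columns, we get $\sqrt{2q^2s}$ times two copies of the direct sum in the proof of Lemma \ref{glue}(b). Hence $\delta(M_1/\sqrt N)=o(1)$, and so $\delta(M_0/\sqrt N)=O(1)$.

Let $\mathbf x_k$ equal $\uu_{t,t+d}\otimes A^T\mathbf w/(qs)$ on block $t$ and zero on the border. Then $M_1(\mathbf x_k,0)=(\mathbf p_k,-\mathbf p_k)$, except at the $2r$ border entries. Moreover $\mathbf p'_k\cdot\mathbf x_k\ge q\sqrt s/2$, and $\mathbf p'_k\cdot\mathbf x_{k'}=0$ for $k'\ne k$. So the Schur complement of $M_1$ in $M_0$ is within $O(\sqrt r)$ of a diagonal matrix with entries of size $\Omega(\sqrt N)$. The extra rows and columns have norm $O(\sqrt N)$, so the block inversion formula gives $\|M_0^{-1}\|=O(N^{-1/2})$.
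\end{proof}

Negate the diagonal entries in the two upper quarters of $M_1$. These are $1$ on the left and $-1$ on the right. All further changes are \emph{wires}. For an open position $(i,j)$, a wire from $j$ to $i$ negates the $(i,j)$ entries of both left quarters.

We regard the first $\kappa-1$ extra indices as nodes too, each a class by itself, and declare the positions between an extra node and any non-extra node open. A wire from an extra node to $i$ negates the two entries of its column belonging to $i$. A wire from $j$ to an extra node negates the entry of its row in the left column $j$. Extend $T$ to these positions by the upper left entries that such wires negate. Let $M$ be the matrix obtained after inserting some set of wires, and put $\lambda=q^2s/2$. Note that $\lambda\asymp N$ and $\lambda\le N/4$.

\begin{lemma}\label{reduce}
There is a coarse integer matrix $E$ with entries $N^{O(1)}$, not depending on the wires, with the following property. Let $F_{ij}=T_{ij}$ if there is a wire from $j$ to $i$, and $F_{ij}=0$ otherwise. Put
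\[Q=\lambda I+E+F.\]
Then $|\det M|=2^n|\det Q|$, and $\pm\det Q\in\detset$.
\end{lemma}
\begin{proof}
Write $M=\left[\begin{smallmatrix}M'&\mathbf y\\\mathbf z^T&1\end{smallmatrix}\right]$ and $B=\frac12(M'-\mathbf y\mathbf z^T)$. Then $\det M=2^n\det B$, and $B$ becomes binary when some rows and columns are negated. Swapping two rows changes the sign of its determinant.

Add each upper row of $B$ to the corresponding lower row. The extra columns, the contribution of $\mathbf y\mathbf z^T$ and all wires cancel in the sum. So the lower rows become
\[\big[\,Z+Y+\Delta-I\quad\ \ I+T\quad\ \ 0\,\big],\]
with the original $T$. Since $T^3=0$, the pivot $I+T$ has determinant $1$, and its inverse $I-T+T^2$ differs from $I$ by a coarse matrix. Let $-Q$ be the Schur complement of this pivot. It is an integer matrix with entries $N^{O(1)}$, and a wire changes just the corresponding entry, by $-T_{ij}$. By \eqref{Z}, the product of $Z$ and a coarse matrix or vector is zero. So without wires, and up to coarse matrices,
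\[-Q\equiv\tfrac12\big[(Z-2I)-(Z+2I)(Z-I)\big]=-\tfrac12Z^2\equiv-\lambda I.\qedhere\]
\end{proof}

By Lemmas \ref{det} and \ref{start} and averaging, there is a border node $j_0$ whose left column $\mathbf g$ in $M_0$ satisfies
\begin{equation}\label{j0}
\|M_0^T\mathbf g-N\e_{j_0}\|=O(N/\sqrt r)=O(N^{0.8}).
\end{equation}
Fix this node, fix a constant $C$ with $K^C\ge\lambda$, and put
\[h=q(K^2-1),\quad L=2^{C+1}Kh,\quad L_1=6CL,\quad J=\lceil N\ell/(K^2h)\rceil,\quad f=\lceil N^{0.2}\rceil.\]
Then $3\mid h$ and $L_1=O(K^7)=O(N^{0.001})$.

\subsection{Tracks}
A \emph{bundle} is a subset of a class, consisting of an \emph{anchor} and some \emph{track nodes}. Bundles are disjoint, and nodes outside them are \emph{plain}. A \emph{track} is a sequence $v_1,\dots,v_m$ of track nodes together with a plain \emph{source} $v_0$. The \emph{exponent} of $v_k$ is $m-k$.

In each block, divide $\lfloor64s(1-10/K^2)\rfloor$ of the classes into bundles of $K^2$ nodes. Each block then has the same number $\tau\asymp N/K^6$ of bundles, and the same number $\nu\sim10\tau$ of spare nodes. Group these bundles into $\tau$ \emph{threads}, each with one bundle from every block. Order the $h$ track nodes of a thread by going $K^2-1$ times through the blocks $1,2,\dots,q$. All other nodes in blocks that are named below are taken from the spare ones.

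The \emph{long track} has source $j_0$. It begins with $L_1$ nodes that cycle through the blocks $1,2,3$, each in a bundle of two nodes. It then runs through all the threads. Let $\Lambda$ be its length. There are also $\ell$ \emph{short tracks}, with distinct sources in block $q$. Each is laid out like the first $L_1$ nodes of the long track.

Put a wire from each source to its $v_1$. Whenever a track steps from a bundle $S$ to a bundle $S'$, give every node of $S'$, including the anchor, exactly one wire from $S$. It comes from the node's predecessor on the track if that lies in $S$, and from the anchor of $S$ otherwise. This takes $O(N)$ wires.

All later wires obey two rules.
\begin{itemize}
\item Wires enter a bundle only as a set of wires from one plain node to all its nodes. We call such a set a wire to the anchor.
\item A wire leaves a track node $v$ only through a \emph{move}, which replaces an existing wire from the anchor of $v$ to a plain node $i$ by the wire from $v$ to $i$.
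\end{itemize}

\begin{lemma}\label{track}
Define $G$ from $Q$ as follows. Replace the column of each anchor by the sum of the columns of its bundle. For each track, replace the column of the source by $\lambda^mQ_{v_0}+\sum_{k=1}^m\pm\lambda^{m-k}Q_{v_k}$, with suitable fixed signs. Delete the rows and columns of track nodes. Then $\det G=\pm\det Q$. A move from a node $v$ of exponent $d$ to $i$ changes only the column of the source of its track, and does so by $\pm\lambda^d\e_i$. The sign depends only on $v$ and the class of $i$.
\end{lemma}
\begin{proof}
For each track node $v$ with anchor $o$, subtract row $o$ from row $v$, and use the variable $\tilde x_v=x_v-x_o$ in place of $x_v$. The change of variables replaces anchor columns by bundle sums. Since $E$ and $T$ are coarse, the row of $v_k$ becomes $\lambda\tilde x_{v_k}\pm\tilde x_{v_{k-1}}$, where $\tilde x_{v_0}=x_{v_0}$. These rows give $\tilde x_{v_k}=\pm\lambda^{-k}x_{v_0}$, and their pivot has determinant $\lambda^m$. Take the Schur complement and absorb this factor into the column of the source. A move does not change a bundle sum, which gives the last claims.
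\end{proof}

The matrix $G$ has order $O(N/K^2)$. We write $\e_i$ or $\e(i)$ for the basis vector of its row $i$.

\subsection{Relations}
\emph{Twins} are two plain nodes $j,\bar j$ of one class, neither of them a source. Let $i,k_1,k_2,\dots$ be distinct non-track nodes to which their class can send wires. Send one wire to each, from $j$ or from $\bar j$ according to the sign wanted. We can thus make the difference of the columns $j$ and $\bar j$ of $G$ equal to
\[\lambda(\e_j-\e_{\bar j})-\e_i+\textstyle\sum_a\pm\e_{k_a}\]
with any prescribed signs. We say that the twins \emph{define} $i$, and call this vector a \emph{relation}. Each pair is used at most once, and later wires from such a pair always leave both twins in parallel, so the relation is preserved.

Each node is defined at most once, in terms of nodes that are defined earlier or never. Hence the quotient $\Gamma_0$ of the column space $\bigoplus\Z\e_i$ by all relations is free on the undefined nodes. Identities below hold in $\Gamma_0$. We impose four kinds of relations, on fresh nodes unless stated otherwise.

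\smallskip\noindent\textbf{Anchors.} Each anchor $o$ is defined by twins in the preceding block, with $\e_o=\lambda(\e_j-\e_{\bar j})$.

\smallskip\noindent\textbf{Amplifiers.} An amplifier consists of twins $(j_k,\bar j_k)$ in block $4+(k\bmod3)$, for $1\le k\le C(L+K-1)$, and a \emph{first pair} of twins in block $4$, which has index $k=0$. Let $\alpha_k$ be the difference of the two basis vectors of pair $k$. Split the positive indices into $C$ runs of length $L+K-1$. Pair $k-1$ defines $j_k$ so that $\alpha_k=\lambda\alpha_{k-1}+\alpha_{k-L}$ for the last $K$ indices of each run, and $\alpha_k=\lambda\alpha_{k-1}$ otherwise. The required positions are open because $3\mid L$. In the first run, induction gives $\alpha_{L+i}=(\lambda^{L+i}+(i+1)\lambda^i)\alpha_0$ for $0\le i<K$. Repeating this in each run gives, in the notation of Lemma \ref{digits},
\begin{equation}\label{amp}
\alpha_{l(L+K-1)+i}=\lambda^i\beta_l\,\alpha_0\quad(l<C,\ 0\le i<L),\qquad\alpha_{C(L+K-1)}=\beta_C\,\alpha_0.
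\end{equation}
We build $2\ell+1$ amplifiers, and call their vectors $\alpha_0$ by the names $\gamma_0,\dots,\gamma_{2\ell}$.

\smallskip\noindent\textbf{Stations.} A station in block $t$ consists of $C$ lists $z_{l,0},\dots,z_{l,10K^2}$, for $0\le l<C$, each list inside one class. It has an \emph{input}, which is a pair $(p,p')$ of existing nodes in block $t$ or $t-1$, and a \emph{unit} $\gamma=\e_p-\e_{p'}$. Twins in block $t-4$ define the nodes $z_{l,i+1}$ so that, modulo $\lambda\Gamma_0$, the difference $\e(z_{l,i+1})-\e(z_{l,i})$ is $\gamma$ for $l=0$, and is $\e(z_{l-1,K})-\e(z_{l-1,0})$ for $l>0$. Therefore
\begin{equation}\label{stat}
\e(z_{l,i})\equiv\e(z_{l,0})+iK^l\gamma\pmod{\lambda\Gamma_0}.
\end{equation}
For each amplifier we build an \emph{auxiliary} station in block $4$, with the first pair as input. We also build $\lceil\tau/q^2\rceil$ \emph{main} stations in every block, in the order $4,5,\dots,q,1,2,3$. The first has unit $\gamma_0$, and each later one takes $(z_{0,1},z_{0,0})$ of the preceding one as input. So all main stations have unit congruent to $\gamma_0$.

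\smallskip\noindent\textbf{Fans.} Let $\mathcal F$ be a set of $f^4$ nodes in block $7$, divided into $f^2$ \emph{cells} of size $f^2$. A fan on $S\subseteq\mathcal F$ is a pair of twins that defines a fresh node $i'$ in block $7$ by
\begin{equation}\label{fan}
\e_{i'}=\lambda(\e_j-\e_{\bar j})+\sum_{i\in S}T_{ij_0}\e_i.
\end{equation}
For each cell we put $4f$ fans on it in block $4$, called \emph{small} fans. We also make the last pair of the amplifier of $\gamma_0$ a fan on all of $\mathcal F$.

\smallskip
The \emph{taps} are the nodes $v_{1+kh}$ of the long track with $0\le k\le J$, and all nodes $v_{1+kh}$ of the short tracks. They lie in block $1$, in distinct bundles. To make moves possible, we add \emph{supply wires} from the anchor of
\begin{itemize}
\item each thread bundle in block $t$, to all list nodes of one main station in block $t+1$, with no station serving more than $q^2$ bundles;
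\item each tap, to all amplifier nodes;
\item the last node of each short track, to all list nodes of the auxiliary stations;
\item each of the first $L_1$ nodes of the long track, to $\mathcal F$ and to the twins of the small fans.
\end{itemize}
The twins for the thread anchors take $2\tau$ spare nodes in each block. Everything else takes $O(\tau/K^2+N^{0.8})=o(\nu)$ nodes in total, so there is room. All wires so far are at distinct open positions, and those between blocks go from a block $t$ to $t+d$ with $|d|\le6$.

\begin{lemma}\label{moves}
The following changes can be made to the column of the source of a track, viewed in $\Gamma_0$.
\begin{enumerate}
\item[(a)] Let $v$ have exponent $d$, and let its anchor supply a station with unit $\gamma$. Suppose each other node of its bundle has made at most two moves to each list. Then for any integer $x$, two moves from $v$ to each list add $\lambda^d\mathbf y$ with $\mathbf y\equiv\mathbf y_0+x\gamma\pmod{\lambda\Gamma_0}$, where $\mathbf y_0$ does not depend on $x$.
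\item[(b)] Let the taps of the track have exponents $d_0,d_0+h,\dots,d_0+D$. For each $i$ there is a \emph{neutral} set of moves from the taps to the amplifier of $\gamma_i$ with the following property. For any integer $|x|<\lambda^{D-2CL}$, replacing it by another such set adds $x\lambda^{d_0+CL}\gamma_i$.
\end{enumerate}
\end{lemma}
\begin{proof}
(a) For $0\le x_l<K$, list $l$ contains at least $4K^2$ disjoint pairs of nodes whose indices sum to $10K^2+x_l$. At most $2K^2$ of its supply wires from this anchor have been moved, so one of these pairs is available. By \eqref{stat} we get $\mathbf y\equiv\mathrm{const}+(\sum_l\pm x_lK^l)\gamma$ with fixed signs. The sum takes $K^C\ge\lambda$ consecutive values.

(b) For each tap and each pair of the amplifier, make a move to exactly one of the two twins. This is a switch whose two states differ by $\alpha_k$ times $\lambda$ to the exponent of the tap. By \eqref{amp}, for each $l<C$ and $L\le d\le D$ we have $L/h=2^{C+1}K$ switches of value $\lambda^{d_0+d}\beta_l\gamma_i$. In the neutral set, put half of these in the state where this value is added. Now apply Lemma \ref{digits}.
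\end{proof}

\subsection{The cofactors}
\begin{lemma}\label{prim}
We can add $O(N\ell/K^2)$ wires, with $O(\ell)$ at each node, and make moves on the short tracks, so that the columns of $G$ other than $G_{j_0}$ are primitive. The map $a$ onto their quotient $\Z$ satisfies
\[\det G=\pm a(G_{j_0}),\qquad\gcd\big(a(\gamma_0),\dots,a(\gamma_{2\ell})\big)=1,\qquad\gcd(a(\gamma_0),\lambda)=1,\]
and $|a(\e_i)|\le\lambda^{O(N/K^2)}$ for all $i$.
\end{lemma}
\begin{proof}
For each relation, subtract the column of one twin from that of the other, and pass to $\Gamma_0$. What remains is a square matrix whose rows are the undefined nodes, all of them plain. For the first pair $(j,\bar j)$ of each amplifier, use $\gamma_i=\e_j-\e_{\bar j}$ as a basis vector in place of $\e_j$. Set aside the $\ell+1$ source columns. The rest is a moderate $(m+\ell+1)\times m$ matrix for some $m$.

Order its rows by blocks $5,6,\dots,q,1,\dots,4$, ending with $\gamma_1,\dots,\gamma_{2\ell},\gamma_0$. Put the second twins of the first pairs in the middle of block $4$. Order the columns by the same sequence of blocks shifted by $-8$. Insert the border rows in the middle of the rows of block $28$, and the border columns in the middle of the columns of block $30$. Insert the extra rows and columns likewise in blocks $40$ and $50$.

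Each block contributes $\nu$ rows and $\nu$ columns, up to errors totalling $o(\nu)$: its $\tau$ thread anchors are defined rows, and their $\tau$ columns make up for the $\tau$ relations lost. Also $r=o(\nu)$. So every position within $5\ell$ of the diagonal either leads from a block $t$ to $t+7$, $t+8$ or $t+9$, or is an open position involving a border or extra node. None of these has been used.

At such a position a wire changes just that entry, by a fixed sign. For the remaining column of a pair of twins we use two parallel wires. For a row $\gamma_i$ we first install a wire to the second twin, and the available change is to redirect it to the first. Apply Lemma \ref{band} to all rows but the last. Then the $m$ columns together with $\gamma_0$ are primitive. The quotient $\Gamma\cong\Z^{\ell+1}$ by these $m$ columns is generated by $\gamma_0,\dots,\gamma_{2\ell}$.

Extend $\gamma_0$ to a basis $\gamma_0,\mathbf c_1,\dots,\mathbf c_\ell$ of $\Gamma$. On each short track make the neutral moves. Its last node has exponent $0$, so by Lemma \ref{moves}(a) and the auxiliary stations we can make the $k$th short source column congruent to $\mathbf c_k$ modulo $\lambda\Gamma$. By Lemma \ref{moves}(b), with $D=L_1-h\ge5CL$, we may still add $\mu\sum x_i\gamma_i$ to it for any $0\le x_i\le N^7$, where $\mu=\lambda^{d_0+CL}$. Apply Lemma \ref{sieve} to these $\ell$ columns in turn, each in the quotient by the previous ones, which has rank at least $2$.

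The final quotient is $\Z$. The $\gamma_i$ generate it, and $\gamma_0$ generates it modulo $\lambda$. By primitivity, the $a(\e_i)$ are, up to a common sign, the cofactors of column $j_0$ in $G$. This gives the formula for $\det G$. The other columns of $G$ have entries $N^{O(1)}$, except for $\ell$ of them with entries $\lambda^{L_1}N^{O(1)}$. This gives the bound.
\end{proof}

From now on only the column $G_{j_0}$ changes, so $a$ is fixed. Write $\Phi=a(G_{j_0})$. Let $\Phi_0$ be its present value, with the sign of $a$ chosen so that $\Phi_0\ge0$, and put $\omega=4\Phi_0/N$.

\begin{lemma}\label{size}
We have $\Phi_0=\Omega(\Had)$. There are real numbers $b_i$, indexed by the non-extra nodes, such that
\[\sum_i(b_i-T_{ij_0})^2\le N^{0.64}\]
and $\lambda^\Lambda a(\e_i)=-\omega b_i$ for plain $i$. For an anchor the same holds with $b_i$ replaced by its sum over the bundle.
\end{lemma}
\begin{proof}
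Consider the track wires, the relations of anchors and small fans, the supply wires of the main stations, and the wires added in Lemma \ref{prim}. There are $O(N)$ of these, and each node meets $O(N^{0.41})$ of them. All other wires number $O(N\ell^2/K+N^{0.81})=o(N)$. Hence the present matrix $M$ has $\|M-M_0\|_F=O(\sqrt N)$ and $\|M-M_0\|=o(\sqrt N)$. So $M$ is nearly orthogonal, and $\Phi_0=\Omega(\Had)$ by Lemmas \ref{det}, \ref{reduce} and \ref{track}.

At most $L_1+2$ nodes send more than $O(N^{0.41})$ wires, and these send $O(N^{0.8})$. So $\|(M-M_0)^T\mathbf g\|=O(N^{0.801})$. With \eqref{j0}, this shows that $\mathbf g'=NM^{-T}\e_{j_0}$ satisfies $\|\mathbf g'-\mathbf g\|=O(N^{0.301})$. Let $b_i$ be half the difference between the upper and lower entries of $\mathbf g'$ belonging to $i$. The same expression for $\mathbf g$ is $T_{ij_0}$, which gives the inequality.

By the proof of Lemma \ref{reduce}, adding $x$ to $Q_{ij_0}$ amounts to adding $-2x$ and $2x$ to the corresponding upper and lower entries of $M$. This multiplies the determinant by $1-4xb_i/N$. Doing so for a plain node $i$, or for all nodes of a bundle with anchor $i$, adds $x\lambda^\Lambda\e_i$ to $G_{j_0}$. Comparing the two effects gives the formulas.
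\end{proof}

\subsection{The last column}
\begin{theorem}\label{main}
There is an absolute constant $c>0$ such that, for every $n\ge1$,
\[d_n>c\,\frac{(n+1)^{(n+1)/2}}{2^n}.\]
\end{theorem}
\begin{proof}
By decreasing $c$ we may assume that $n$ is large. Let $\xi$ be an integer with $0\le\xi\le\Phi_0/2$. By Lemmas \ref{reduce}, \ref{track} and \ref{size}, it suffices to achieve $\Phi=\xi$. The taps of the long track have least exponent $d_0=\Lambda-1-Jh$. Put $d_1=d_0+CL$, so $d_1<\Lambda-L_1$. Begin by making the neutral moves from these taps to every amplifier.

\smallskip\noindent\emph{Low digits.} For $d=0,1,\dots,d_1-1$ in turn, apply Lemma \ref{moves}(a) to the node of exponent $d$ on the long track and the main station that its anchor supplies. Since $a(\gamma_0)$ is invertible modulo $\lambda$, we can pass from $\Phi\equiv\xi\pmod{\lambda^d}$ to $\Phi\equiv\xi\pmod{\lambda^{d+1}}$. We end with $\Phi\equiv\xi\pmod{\lambda^{d_1}}$. By Lemma \ref{size}, a move from $v_k$ changes $\Phi$ by $O(N^{0.32}\omega\lambda^{-k})$, and each $v_k$ has made $O(\ell L)$ moves. So we still have $\Phi=(1+o(1))\Phi_0$.

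\smallskip\noindent\emph{Leading digits.} Lemma \ref{size} gives $\sum_{i\in\mathcal F}|b_i-T_{ij_0}|=o(f^4)$. So at least half of the nodes $i\in\mathcal F$ have $\frac12\le|b_i|\le2$. By \eqref{fan}, at least $2f^3$ of the small fans have
\[\tfrac12f^2\le\lambda|b_j-b_{\bar j}|\le2f^2.\]
Call these nodes and fans \emph{good}. The fan on all of $\mathcal F$ likewise has $\lambda|b_j-b_{\bar j}|\ge f^4/2$. By \eqref{amp} and $\beta_C\le\lambda^{2CL}$, this gives
\begin{equation}\label{lower}
|a(\gamma_0)|\ge\omega\lambda^{-\Lambda-3CL}.
\end{equation}

We now list families of independent two-state switches. The \emph{size} of a switch is the absolute difference that it makes to $\Phi$. Put $\omega_k=\omega\lambda^{-k}$.
\begin{itemize}
\item The family $\mathcal A$ has one switch for each anchor or plain node in a block other than $20$, namely whether $j_0$ has a wire to it. We exclude $\mathcal F$, the twins of the small fans, and the anchor of the first node of the long track. Each size is at most $N^{0.33}\omega$.
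\item For $0\le k\le L_1$, the family $\mathcal B_k$ has one switch for each good $i\in\mathcal F$, namely whether $v_k$ makes a move to $i$. For $k=0$ we use a wire from $j_0$ instead of a move. Each size is at most $2\omega_k$, and the total is at least $f^4\omega_k/4$.
\item For $0\le k<L_1$, the family $\mathcal C_k$ has one switch for each good fan. Here $v_k$ makes a move, or for $k=0$ sends a wire, to exactly one of the two twins. Each size is at most $2f^2\omega_{k+1}$, and the total is at least $f^5\omega_{k+1}\ge4\omega_k$.
\end{itemize}
In the sequence $\mathcal A,\mathcal B_0,\mathcal C_0,\mathcal B_1,\dots,\mathcal B_{L_1}$, each size in one family is at most the total of the next family.

Put every switch in the state that makes $\Phi$ smaller. The family $\mathcal A$ covers $(\frac12+o(1))N$ nodes, so by Lemma \ref{size} it has total size $(2+o(1))\Phi_0$ and lowers $\Phi$ by $(2+o(1))\Phi_0$. The other families change $\Phi$ by $O(N^{0.92}\omega)=o(\Phi_0)$. Thus $\xi-\Phi$ is nonnegative and less than the total of $\mathcal A$. Go through the families in order, flipping each switch for which $\Phi$ stays at most $\xi$. After each family, $\xi-\Phi$ is at most the largest size in it. We end with
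\[0\le\xi-\Phi\le2\omega\lambda^{-L_1}.\]
All these changes are multiples of $\lambda^{\Lambda-L_1}$, so $\xi-\Phi=z\lambda^{d_1}$ for an integer $z$.

\smallskip\noindent\emph{Remaining digits.} By \eqref{lower} and $L_1=6CL$,
\[|z/a(\gamma_0)|\le2\lambda^{Jh+1-4CL}.\]
Since the $a(\gamma_i)$ have greatest common divisor $1$, we can write $z=\sum_ix_i\,a(\gamma_i)$ with $0\le x_i<|a(\gamma_0)|$ for $i\ge1$. Then $|x_0|\le|z/a(\gamma_0)|+\sum_i|a(\gamma_i)|$. Now $|a(\gamma_i)|\le\lambda^{O(N/K^2)}$, while $Jh\ge N\ell/K^2$. Hence $|x_i|<\lambda^{Jh-2CL}$ for all $i$. By Lemma \ref{moves}(b), changing the moves from the taps to the amplifiers adds $\lambda^{d_1}\sum_ix_i\,a(\gamma_i)=z\lambda^{d_1}$ to $\Phi$. These moves use supply wires that the other two stages have not touched. Now $\Phi=\xi$.
\end{proof}

\begin{corollary}
Both $d_n$ and $|\detset|$ are $\Theta\big((n+1)^{(n+1)/2}/2^n\big)$. For every $N\ge2$, each multiple of $2^{N-1}$ of absolute value at most $cN^{N/2}$ is the determinant of a sign matrix of order $N$.
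\end{corollary}
\begin{proof}
We have $d_n\le|\detset|\le2\Had+1$, where the second inequality is Hadamard's. So the first claim follows from Theorem \ref{main}. The second is that theorem restated for sign matrices, where negating a row changes the sign of the determinant.
\end{proof}

\end{document}
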